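# The KP-II equation with white noise initial data on a half-plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the KP-II equation for all positive times when the initial datum is two-dimensional white noise, multiplied by any bounded function that vanishes on a right half-plane. The solution is smooth and is a limit of classical solutions with mollified, renormalized data. It does not depend on the mollifier. As $t\downarrow0$ its fluctuation converges to the initial noise, while its mean diverges like $t^{-1/2}$ with an explicit profile. The tau function is a continuum directed polymer with infinitely many layers, which we control through chaos expansions and overlap times.

## 1 Introduction

### 1.1 Background and main results

Let $\xi$ be Gaussian white noise on $\mathbb R^2$, and consider the KP-II equation
$$\partial_x\Big(u_t+\tfrac1{12}u_{xxx}+\tfrac12uu_x\Big)+\tfrac14u_{yy}=0.\tag{1.1}$$
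Bourgain [Bo] constructed a global solution $\Phi(V)$ for each real datum $V\in L^2(\mathbb R^2)$, depending analytically on $V$. Hadac, Herr and Koch [HHK] reached the scale-invariant space $\dot H^{-1/2,0}$. See [HST] for the torus and [Ch] for large localized data.

The spaces $H^{s_1,s_2}$ are critical for (1.1) when $s_1+2s_2=-\frac12$. White noise belongs to them locally only when $s_1,s_2<-\frac12$, so it lies a full derivative below scaling. For KdV, where white noise is subcritical, such data were treated on the circle in [QV, Oh] and on the line in [KMV]. We study the two-dimensional question: do classical solutions of (1.1) converge when their data approximate white noise? We know of no earlier result of this kind, even locally in time or for noise confined to a bounded set.

**Definition 1.1.** Let $\mathcal A_1>\mathcal A_2>\cdots$ be the stationary Airy line ensemble. For $p=(t,x,y)$ with $t>0$, put
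$$X_i^p(y')=x+\frac{(y'-y)^2}t-t^{1/3}\mathcal A_i\big(t^{-2/3}(y'-y)\big).$$
Let $\psi^p_k$ be the $k$-point correlation function of these lines, and let $\rho_p=\psi_1^p$. For bounded, compactly supported $V$ define
$$Z_V(p)=\mathbf E\exp\Big(\sum_i\int V(X_i^p(y'),y')\,dy'\Big).$$

We use the following formula of Quastel and Rodriguez, written in our normalization. For the earlier connection between KP-II and the Airy process, see [QRe].

**Theorem 1.2** ([QRo, Section 5]). *For real $V\in C_c^\infty(\mathbb R^2)$ and $t>0$, we have $\Phi(V)=2\partial_x^2\log Z_V$.*

**Definition 1.3.** Let $\mathfrak B_L$ be the set of bounded measurable real functions on $\mathbb R^2$ that vanish for $x>L$. We say $g_j\to g$ *boundedly* if the $g_j$ are uniformly bounded and converge almost everywhere. For $g\in\mathfrak B_L$, writing $q_i=(x_i,y_i)$, set
$$\mathcal Z_g(p)=1+\sum_{k\ge1}\int_{y_1<\dots<y_k}\psi_k^p(q_1,\dots,q_k)\prod_{i=1}^kg(q_i)\,\xi(dq_i),\qquad u_g=2\partial_x^2\log\mathcal Z_g.\tag{1.2}$$

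Let $\chi\in C_c^\infty(\mathbb R^2)$ be a probability density, even in each variable. Put $\chi_\delta=\delta^{-3}\chi(x/\delta,y/\delta^2)$ and $\mathsf r=\chi*\chi$. For a Brownian motion $B$ with generator $\partial_x^2$, define
$$c_1=\int_0^\infty\mathbf E\,\mathsf r(B_s-B_0,s)\,ds,\qquad \theta_y=\int_0^\infty\mathsf r(B_{y+s}-B_y,s)\,ds-c_1,\qquad c_2=\int_0^\infty\mathbf E\,\theta_0\theta_y\,dy.$$

The series (1.2) is an infinite-layer version of the partition function of O'Connell and Warren [OW].

**Theorem 1.4.** *Let $g\in\mathfrak B_L$.*

*(i) For each $p$, the series (1.2) converges almost surely. It has a version that is smooth and strictly positive on $\{t>0\}$, and $u_g$ solves (1.1) there. If $g_j\to g$ boundedly in $\mathfrak B_L$, then $u_{g_j}\to u_g$ in probability in $C^\infty(\{t>0\})$.*

*(ii) Suppose that $g\in C_c^\infty$, and let*
$$V_\delta=g\,(\chi_\delta*\xi)-c_1\delta^{-1}g^2-c_2g^4.$$
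*Then $\Phi(V_\delta)\to u_g$ in probability in $C^\infty(\{t>0\})$ as $\delta\to0$.*

*(iii) For every $\varphi\in C_c^\infty(\mathbb R^2)$, as $t\downarrow0$,*
$$\langle u_g(t)-\mathbb Eu_g(t),\varphi\rangle\to\xi(g\varphi)\quad\text{in }L^1.$$
*Moreover, in the sense of distributions,*
$$\sqrt t\;\mathbb Eu_g(t,x,y)\to-\frac1{\pi^2}\int_x^\infty\frac{g(x',y)^2}{\sqrt{x'-x}}\,dx'.$$

**Remark 1.5.** No smallness is assumed, and $g$ need not decay as $x\to-\infty$ or $|y|\to\infty$. One-sided hypotheses of this type are familiar for KdV [GR]. The vanishing of $g$ on the right is essential to our proof: we do not treat noise on the whole plane or on the torus. We also do not claim uniqueness among all weak solutions. The solution is singled out by (i) and (ii) as a limit of classical ones.

The main technical result is an estimate as $t\downarrow0$, when the density of lines diverges. It says that $\log\mathcal Z_g$, which has size $t^{-1/2}$, is an explicit Gaussian up to a polylogarithmic error. By translation we take $L=0$ in all proofs.

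**Theorem 1.6.** *Define*
$$Y_g(p)=\log\mathcal Z_g(p)-\xi(g\rho_p)+\tfrac12\|g\rho_p\|^2.$$
*For each $A\ge2$ there is $C$ such that $\mathbb E\,Y_g(p)^2\le C|\log t|^4$ whenever $g\in\mathfrak B_0$, $|g|\le A$, $x\ge-A$ and $t\le\frac12$.*

The method comes from the intermediate disorder limits of Nica [Ni] and Corwin and Nica [CN], which extend [AKQ] to several paths. There, a partition function of non-intersecting paths is expanded in Wiener chaos and its kernels are shown to converge in $L^2$. The series is controlled by exponential moments of the overlap time of two independent ensembles.

Those overlap bounds are for a fixed number of paths. Here about $t^{-1/2}$ paths meet the noise and the overlap diverges. We therefore center the overlap, and estimate it by a regularized determinant after conditioning on one ensemble.

The two counterterms in (ii) are those of the Wong–Zakai theorem for the stochastic heat equation [HP]. Our treatment of them follows the Feynman–Kac approach of [GT].

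### 1.2 Applications of Theorem 1.4

**Corollary 1.7** (Riemann problem). *Let $g=\mathbf 1_{x<0}$. There are random data in $C_c^\infty(\mathbb R^2)$ whose solutions converge to $u_g$ in probability in $C^\infty(\{t>0\})$. The solution $u_g$ determines the restriction of $\xi$ to $\{x<0\}$, and $\sqrt t\,\mathbb Eu_g(t)\to-2\pi^{-2}\sqrt{x_-}$ as $t\downarrow0$.*

*Proof.* Approximate $g$ boundedly by functions in $C_c^\infty\cap\mathfrak B_0$, and take a diagonal sequence in (i) and (ii). The other claims follow from (iii). ∎

**Corollary 1.8** (Small random waves). *Let $g\in C_c^\infty$ and $g_\alpha=g(\alpha^2x,\alpha^4y)$. Let $v_\alpha$ solve (1.1) with datum*
$$\alpha g_\alpha\,(\chi*\xi)-c_1\alpha^2g_\alpha^2-c_2\alpha^4g_\alpha^4.$$
*As $\alpha\to0$, the field $\alpha^{-4}v_\alpha(\alpha^{-6}t,\alpha^{-2}x,\alpha^{-4}y)$ converges in law to $u_g$.*

*Proof.* The rescaled field solves (1.1), and its datum has the law of $V_\delta$ with $\delta=\alpha^2$. ∎

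### 1.3 Outline

Section 2 deduces Theorem 1.4 from Theorem 1.6 and Propositions 2.2–2.5. Section 3 proves Propositions 2.2–2.4. Section 4 estimates overlap times. Section 5 applies these estimates to prove Proposition 2.5 and Theorem 1.6.

### 1.4 Notation

We write $\mathbf P,\mathbf E$ for averages over paths and $\mathbb P,\mathbb E$ for averages over the noise. Unmarked norms are $L^2$ norms, and $\mathcal E(f)=\exp(\xi(f)-\frac12\|f\|^2)$. The heat kernel is $h(x,y)=(4\pi y)^{-1/2}e^{-x^2/4y}\mathbf 1_{y>0}$. A path $\gamma$ has occupation measure $\ell^\gamma=\delta_{\gamma(y)}(dx)\,dy$. We set $\Pi=\{x\le0\}$.

Fix an even smooth probability density $\eta$ supported in $[-1,1]$, and put $\eta_r=r^{-1}\eta(\cdot/r)$. Convolution with $\eta_r$ acts on the first coordinate unless stated otherwise.

## 2 Definitions and Proof of Main Results

### 2.1 The Airy line ensemble

We use the following facts from [PS, Jo, CH, DV]. The lines are continuous and strictly ordered, and only finitely many meet a compact set. They are determinantal with kernel
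$$K(z,s;z',s')=\begin{cases}\displaystyle\int_0^\infty e^{\lambda(s-s')}\mathrm{Ai}(z+\lambda)\mathrm{Ai}(z'+\lambda)\,d\lambda,&s\le s',\\[2mm]\displaystyle-\int_{-\infty}^0e^{\lambda(s-s')}\mathrm{Ai}(z+\lambda)\mathrm{Ai}(z'+\lambda)\,d\lambda,&s>s'.\end{cases}\tag{2.1}$$
Point counts at a fixed time are distributed as sums of independent Bernoulli variables. The density $\rho(z)=\int_z^\infty\mathrm{Ai}^2$ satisfies
$$\rho(z)\le C(1+z_-)^{1/2}e^{-2z_+},\qquad\rho(z)\sim\pi^{-1}|z|^{1/2}\quad(z\to-\infty).\tag{2.2}$$

By [Jo, CQR], $\sup_s(\mathcal A_1(s)-s^2)$ has distribution function $F_{\rm GOE}(4^{1/3}\,\cdot)$. The Tracy–Widom tail bounds and stationarity give, for $R,S\ge1$,
$$F_{\rm GOE}(-4^{1/3}R)\ge e^{-CR^3},\qquad\mathbf P\big(\mathcal A_1(s)\ge s^2/2\text{ for some }|s|\ge S\big)\le Ce^{-cS^3}.\tag{2.3}$$
In particular, the lines $X_i^p$ meet $\Pi$ only inside a random compact set. Restricting to the event that they avoid $\Pi$ shows that, for compactly supported $V\in\mathfrak B_0$,
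$$Z_V(p)\ge F_{\rm GOE}\big((4/t)^{1/3}x\big)>0.\tag{2.4}$$

For fixed $p$, the *Airy coordinates* of a point $(x',y')$ are
$$s=t^{-2/3}(y'-y),\qquad z=s^2+t^{-1/3}(x-x').\tag{2.5}$$

### 2.2 The one-particle kernel

**Definition 2.1.** For $\lambda\ge0$, let
$$a_\lambda(x',y')=\frac1{2\pi i}\int_{\kappa+i\mathbb R}e^{tw^3/3+(y'-y)w^2-(x-x'+\lambda)w}\,dw,\qquad t\kappa+y'-y>0.$$
Define $b_\lambda$ in the same way, with $y-y'$ in place of $y'-y$. These functions solve the forward and backward heat equations respectively. Put
$$m_k(\lambda,\lambda';q_1,\dots,q_k)=b_\lambda(q_k)\,h(q_k-q_{k-1})\cdots h(q_2-q_1)\,a_{\lambda'}(q_1),$$
$$M[V]=\sum_{k\ge1}\int m_k\prod_iV(q_i)\,dq_i,\qquad M_g=\sum_{k\ge1}\int m_k\prod_ig(q_i)\,\xi(dq_i).$$

Fix a compact box $\Omega\subset\{t>0\}$ and an integer $n\ge3$, both arbitrary. Let $\mathcal H$ be the Hilbert space of functions of $(p,\lambda,\lambda')\in\Omega\times\mathbb R_+^2$ with
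$$\|M\|_{\mathcal H}^2=\sum_{|\alpha|\le n}\int|\partial^\alpha M|^2e^{\lambda+\lambda'}.$$
Sobolev embedding gives $|\partial^\alpha M|\le C\|M\|_{\mathcal H}e^{-(\lambda+\lambda')/2}$ for $|\alpha|\le n-3$. By Hadamard's inequality, the Fredholm series
$$\det(1+M)=\sum_{j\ge0}D_j(M),\qquad D_j(M)=\frac1{j!}\int_{\mathbb R_+^j}\det[M(\lambda_a,\lambda_b)]_{a,b=1}^j\,d\lambda,$$
converges in $C^{n-3}(\Omega)$, uniformly on bounded subsets of $\mathcal H$. It therefore defines a continuous map $\mathcal H\to C^{n-3}(\Omega)$.

**Proposition 2.2.** *For compactly supported $V\in\mathfrak B_0$, we have $Z_V=\det(1+M[V])$. For $g\in\mathfrak B_0$, the series $M_g$ converges in $L^m(\mathbb P;\mathcal H)$ for every finite $m$. If $g_j\to g$ boundedly in $\mathfrak B_0$, then $M_{g_j}\to M_g$ in $L^2(\mathbb P;\mathcal H)$.*

**Proposition 2.3.** *If $g\in C_c^\infty\cap\mathfrak B_0$, then $M[V_\delta]\to M_g$ in $L^2(\mathbb P;\mathcal H)$.*

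**Proposition 2.4.** *For each $p$, the series (1.2) converges almost surely to $\det(1+M_g)$, and $\mathbb E\mathcal Z_g(p)\le1$.*

**Proposition 2.5.** *If $g,g'\in\mathfrak B_0$ agree outside a closed set $W$ and $t\le\frac12$, then*
$$\mathbb E|\mathcal Z_g(p)-\mathcal Z_{g'}(p)|\le2\,\mathbf P(\text{some }X_i^p\text{ meets }W).$$

### 2.3 Convergence of classical solutions – Proof of Theorem 1.4 (i), (ii)

Suppose first that $g\in C_c^\infty$. By Propositions 2.2–2.4, $Z_{V_\delta}$ converges in probability in $C^\infty$ to $\det(1+M_g)$, which is a smooth version of $\mathcal Z_g$. The bound (2.4) passes to the limit, so the logarithms converge as well. Theorem 1.2 now gives (ii). Passing to the limit in (1.1) shows that $u_g$ is a solution.

A general $g\in\mathfrak B_0$ is a bounded limit of such functions. By Proposition 2.2, the bound (2.4) and equation (1.1) pass to the limit once more. The same proposition gives the continuity in $g$. ∎

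### 2.4 The initial datum – Proof of Theorem 1.4 (iii)

Let $S_t$ be the unitary group of the linearization of (1.1). Differentiating Theorem 1.2 at $V=0$ gives $2\int\varphi_{xx}(x,y)\rho_p\,dx\,dy=S_t^*\varphi$. Hence
$$\langle u_g(t),\varphi\rangle=\xi(gS_t^*\varphi)-\int\varphi_{xx}\|g\rho_p\|^2dx\,dy+2\int\varphi_{xx}Y_g(p)\,dx\,dy.\tag{2.6}$$
The first term tends to $\xi(g\varphi)$ in $L^2(\mathbb P)$.

In the second term, substitute $y'=y+\sqrt t\,v$ and write $w=v^2+x-x'$. This gives
$$\sqrt t\,\|g\rho_p\|^2=\iint g(x',y+\sqrt t\,v)^2\,t^{1/3}\rho(t^{-1/3}w)^2\,dx'dv.$$
By (2.2), $t^{1/3}\rho(t^{-1/3}w)^2$ tends to $w_-/\pi^2$ and is at most $C(1+w_-)e^{-w_+}$. Translations are continuous in $L^1_{\rm loc}$, so
$$\sqrt t\,\|g\rho_p\|^2\to\frac4{3\pi^2}\int g(x',y)^2(x'-x)_+^{3/2}dx'\quad\text{in }L^1_{\rm loc}(dx\,dy).$$
Since $\sqrt t\,\mathbb EY_g\to0$ by Theorem 1.6, differentiating twice in $x$ gives the stated limit of the mean.

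It remains to show that the last term of (2.6) concentrates. Choose $A\ge2$ bounding $|g|$ and bounding $|x|$ on the support of $\varphi$. Let $g^y=g\,\mathbf 1_{|y'-y|\le t^{1/4}}$. In Airy coordinates, $g$ and $g^y$ agree outside
$$\{z\ge s^2-R,\ |s|\ge S\},\qquad R=At^{-1/3},\quad S=t^{-5/12}.$$
For small $t$ we have $S^2\ge2R$. Proposition 2.5, (2.3) and (2.4) then give
$$\mathbb E|\log\mathcal Z_g(p)-\log\mathcal Z_{g^y}(p)|\le Ce^{CR^3-cS^3}\to0.$$
Also $\|(g-g^y)\rho_p\|\to0$ by (2.2). Both limits are uniform on the support of $\varphi$, so we may replace $Y_g(p)$ by $Y_{g^y}(p)$.

These new variables are independent when their $y$-coordinates differ by more than $2t^{1/4}$. By Theorem 1.6,
$$\mathrm{Var}\int\varphi_{xx}Y_{g^y}(p)\,dx\,dy\le Ct^{1/4}|\log t|^4\to0.\qquad∎$$

## 3 Determinantal Kernels and $L^2$ Convergence

### 3.1 Kernel bounds – Proof of Proposition 2.2

**Lemma 3.1.** *There is $c>0$ such that, with $\omega(x,y)=e^{-|x|-c|y|^3}$,*
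$$\big|\partial^\alpha\big(b_\lambda(q_k)a_{\lambda'}(q_1)\big)\big|\le C_\alpha e^{-\lambda-\lambda'}\omega(q_1)\omega(q_k)$$
*for $p\in\Omega$ and $q_1,q_k\in\Pi$ with $y_1\le y_k$. The derivatives are in $(p,\lambda,\lambda')$.*

*Proof.* Put $s=y'-y$. At $w=\kappa+iv$, the exponent defining $a_\lambda$ has real part
$$t\kappa^3/3+s\kappa^2-(x-x'+\lambda)\kappa-(t\kappa+s)v^2.$$
Choose $\kappa=1+3s_-/(2t)$. Then $t\kappa+s\ge t$, and for $s<0$ the first two terms sum to $\kappa^2(t/3-|s|/2)$. Derivatives only insert polynomials in $w$. Thus, on $\Pi$,
$$|\partial^\alpha a_\lambda|\le Ce^{-\lambda-|x'|+s_+-cs_-^3}.$$
The same bound holds for $b_\lambda$ with $-s$ in place of $s$. Finally, $s_1\le s_k$ implies $(s_1)_+\le(s_k)_+$ and $(s_k)_-\le(s_1)_-$, which gives the claim. ∎

We have $\int h(x,y)^2dx=(8\pi y)^{-1/2}$. Integrating out the space variables and the intermediate times gives, for $k\ge2$,
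$$\int_{\Pi^k}|\partial^\alpha m_k|^2\le\frac{C^ke^{-2\lambda-2\lambda'}}{\Gamma(\frac{k-1}2)}\int_0^\infty T^{(k-3)/2}e^{-cT^3}dT\le\frac{C^ke^{-2\lambda-2\lambda'}}{(k!)^{1/3}}.\tag{3.1}$$
The final bound is immediate for $k=1$. The Itô isometry and hypercontractivity give the convergence of $M_g$. Dominated convergence gives its continuity in $g$.

Now let $V$ be bounded with compact support. At $p=(1,0,0)$, in Airy coordinates,
$$a_\lambda=e^{-s^3/3+zs+\lambda s}\mathrm{Ai}(z+\lambda).$$
For $s>s'$, the integral in (2.1) taken over all of $\mathbb R$ is a conjugated heat kernel [Jo]. After conjugation and scaling, the lines $X^p$ therefore have kernel
$$K_p(q,q')=\int_0^\infty a_\lambda(q)b_\lambda(q')\,d\lambda-h(q-q').$$

As a formal power series in $\zeta$,
$$\log Z_{\zeta V}=\sum_k\frac{(-1)^{k-1}\zeta^k}k\int\prod_{i\in\mathbb Z/k}V(q_i)K_p(q_i,q_{i+1})\,dq.$$
Expand each factor $K_p$. Cycles consisting only of heat kernels vanish, because $h$ orders the times strictly. Cutting each remaining cycle at its other factors gives $\sum_j(-1)^{j-1}j^{-1}\mathrm{Tr}\,M[\zeta V]^j$.

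Thus $Z_{\zeta V}$ and $\det(1+M[\zeta V])$ have the same Taylor series, and both are entire in $\zeta$. For $Z_{\zeta V}$ this follows from Jensen's inequality in time and the exponential moments of point counts. Hence they are equal. Identities of this type appear in [BCR]. ∎

### 3.2 Mollified noise – Proof of Proposition 2.3

Let $g\in\mathfrak B_0$ have compact support in $\{|y|\le T-1\}$. On paths indexed by $[-T,T]$, define the signed measure
$$\nu(dB)=\int a_{\lambda'}(x',-T)\,b_\lambda(B_T,T)\,\mathbf P_{x'}(dB)\,dx',$$
restricted to paths that meet the support of $g$. For bounded $V$ vanishing outside that support, the Feynman–Kac formula gives
$$M[V]=\int\big(e^{\langle V,\ell^B\rangle}-1\big)\,\nu(dB).\tag{3.2}$$

Taking a fixed large $\kappa$ in Definition 2.1 shows that $|\partial^\alpha\nu|\le Ce^{-\lambda-\lambda'}\mu$. Here $\mu$ is the finite measure obtained from $\nu$ by replacing $a_{\lambda'}b_\lambda$ with $e^{\kappa|B_{-T}|+\kappa|B_T|}$. It suffices to prove $L^2(\mathbb P)$ convergence for each $(p,\lambda,\lambda')$ and each $\partial^\alpha\nu$. The bounds below then give convergence in $\mathcal H$ by domination.

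Now assume that $g$ is smooth, and put $\ell_\delta=\chi_\delta*(g\ell^B)$. Then
$$e^{\langle V_\delta,\ell^B\rangle}=e_\delta(B)\,\mathcal E(\ell_\delta),\qquad e_\delta=\exp\Big(\tfrac12\|\ell_\delta\|^2-\frac{c_1}\delta\langle g^2,\ell^B\rangle-c_2\langle g^4,\ell^B\rangle\Big).$$

**Lemma 3.2.** *The functions $e_\delta$ are bounded in $L^2(\mu)$ and converge weakly to $1$.*

*Proof.* Let $\theta^\delta_y$ be $\theta_{y/\delta^2}$ evaluated on the path $\delta^{-1}B_{\delta^2\cdot}$. It is bounded and centered. It depends only on the increments of $B$ in $[y,y+D\delta^2]$, for a constant $D$.

For bounded adapted $G$, put $I_\delta(G)=\delta^{-1}\int G_y\theta^\delta_y\,dy$. Divide time into blocks of length $D\delta^2$. The contributions of the even blocks are martingale differences, as are those of the odd blocks. Each is at most $C\delta\|G\|_\infty$. Azuma's inequality and orthogonality give
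$$\mathbf Ee^{\gamma I_\delta(G)}\le e^{C\gamma^2\|G\|_\infty^2},\qquad\mathbf EI_\delta(G)^2\le C\,\mathbf E\int G^2.\tag{3.3}$$

With $\mathsf r_\delta=\chi_\delta*\chi_\delta$ we have
$$\tfrac12\|\ell_\delta\|^2=\int\!\!\int_0^\infty g(B_y,y)\,g(B_{y+s},y+s)\,\mathsf r_\delta(B_{y+s}-B_y,s)\,ds\,dy.$$
Expanding the second factor $g$ around $(B_y,y)$ yields
$$\tfrac12\|\ell_\delta\|^2-\frac{c_1}\delta\langle g^2,\ell^B\rangle=I_\delta(g^2)+\delta\,\tilde I_\delta(gg_x)+O(\delta),$$
where the error bound is deterministic. Here $\tilde I_\delta$ is defined like $I_\delta$, with $\theta_0$ replaced by $\int_0^\infty(B_s-B_0)\,\mathsf r(B_s-B_0,s)\,ds$. This variable is centered by symmetry, so $\tilde I_\delta$ also satisfies (3.3).

All moments of $e_\delta$ under $\mathbf P_{x'}$ are therefore bounded, uniformly in $x'$ and $\delta$. The Cauchy–Schwarz inequality gives the bound in $L^2(\mu)$.

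The functional central limit theorem for finitely dependent sequences gives
$$\Big(B,\ \delta^{-1}\int_{-T}^\cdot\theta^\delta\Big)\Rightarrow\big(B,\sqrt{2c_2}\,W\big),$$
where $W$ is a standard Brownian motion. It is independent of $B$, because $\theta$ is even in the increments of $B$. By the second bound in (3.3), we may approximate $g(B_y,y)^2$ by step processes. Hence $I_\delta(g^2)\Rightarrow\sqrt{2c_2}\int g^2dW$ jointly with $B$.

The resulting limit of $e_\delta$ has conditional mean $1$ given $B$. Uniform integrability finishes the proof. ∎

**Lemma 3.3.** *For two paths $B,B'$, the function $\exp\langle\ell_\delta,\ell'_\delta\rangle$ converges strongly in $L^2(\mu\otimes\mu)$.*

*Proof.* Let $\Psi_k$ be the density of $\int(g\ell^B)^{\otimes k}\mu(dB)$. As in (3.1), $\sum_k\gamma^k\|\Psi_k\|^2/k!<\infty$ for every $\gamma>0$. Since
$$\iint\langle\ell_\delta,\ell'_\delta\rangle^kd\mu\,d\mu=\|\chi_\delta^{\otimes k}*\Psi_k\|^2\le\|\Psi_k\|^2,$$
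all exponential moments of the overlap are uniformly bounded. Moreover,
$$\iint\langle\ell_\delta,\ell'_\delta\rangle\langle\ell_\epsilon,\ell'_\epsilon\rangle\,d\mu\,d\mu=\|(\chi_\delta\otimes\chi_\epsilon)*\Psi_2\|^2\to\|\Psi_2\|^2$$
as $\delta,\epsilon\to0$. So the overlaps are Cauchy in $L^2$, and the lemma follows. ∎

The variable $\int(\mathcal E(\ell_\delta)-1)\,d\nu$ is obtained from $M_g$ by convolving the chaos kernels with $\chi_\delta$ in each argument. It therefore converges to $M_g$. By (3.2), its mean square distance from $M[V_\delta]$ equals
$$\iint(e_\delta(B)-1)(e_\delta(B')-1)\,e^{\langle\ell_\delta,\ell_\delta'\rangle}\,\nu(dB)\nu(dB').$$
This tends to zero by Lemmas 3.2 and 3.3. ∎

We also need an approximation that stays white in $y$. Let $M_g^r$ be obtained by convolving the chaos kernels of $M_g$ with $\eta_r$ in each argument. Then $\mathcal Z_g^r:=\det(1+M_g^r)$ converges in probability to $\det(1+M_g)$ as $r\to0$.

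**Lemma 3.4.** *For $g\in\mathfrak B_0$ and each $p$, almost surely*
$$\mathcal Z_g^r(p)\ge\mathbf E\prod_i\mathcal E\big(\eta_r*(g\ell^{X_i^p})\big).$$

*Proof.* Suppose first that $g$ has compact support, and put
$$V=g\,\big((\eta_r\otimes\eta_\epsilon)*\xi\big)-\tfrac12\|\eta_r\|^2g^2.$$
For every continuous path $\gamma$, as $\epsilon\to0$, the weight $e^{\langle V,\ell^\gamma\rangle}$ converges in $L^2(\mathbb P)$ to $\mathcal E(\eta_r*(g\ell^\gamma))$. Its norm is bounded independently of $\gamma$ and $\epsilon$. By (3.2), $M[V]\to M_g^r$.

Now apply Fatou's lemma to $Z_V=\det(1+M[V])$ along an almost surely convergent subsequence. For general $g$, truncate to large boxes and apply Fatou's lemma again. ∎

### 3.3 The chaos series – Proof of Proposition 2.4

The Malliavin derivative of $M_g(\lambda,\lambda')$ at $q$ factors as $g(q)\,\mathbf b_\lambda(q)\,\mathbf a_{\lambda'}(q)$. Here $\mathbf a$ is a chaos series in the noise at times before $q$, and $\mathbf b$ is one in the noise at later times.

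Take $f\in C_c^\infty$ and let $\mathbb Q=\mathcal E(f)\mathbb P$. Let $M^{(\tau)}$ be the $\mathbb Q$-conditional expectation of $M_g$ given the noise up to time $\tau$. It starts at $M^{(-\infty)}=M[gf]$. By the Clark–Ocone formula, its integrand against the $\mathbb Q$-white noise $\xi-f$ is
$$g(q)\,\mathbb E_{\mathbb Q}[\mathbf b_\lambda(q)]\,\mathbf a_{\lambda'}(q).$$
For each $q$ this has rank one in $(\lambda,\lambda')$. Determinants are affine along rank-one directions, so Itô's formula for $D_j(M^{(\tau)})$ has no second-order term. All moments are finite, so $D_j(M^{(\tau)})$ is a martingale. In particular,
$$\mathbb E[D_j(M_g)\mathcal E(f)]=D_j(M[gf]).\tag{3.4}$$

By (3.1), $\zeta\mapsto\det(1+M_{\zeta g})$ is almost surely entire. Its $k$-th Taylor coefficient $C_k$ involves only $D_1,\dots,D_k$ and lies in $L^2(\mathbb P)$. By (3.4) and Proposition 2.2,
$$\mathbb E[C_k\mathcal E(f)]=\int_{y_1<\dots<y_k}\psi_k^p\prod_i(gf)(q_i)\,dq.$$
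The variables $\mathcal E(f)$ are total in $L^2(\mathbb P)$, so $C_k$ is the $k$-th term of (1.2). This proves the first claim.

Now take $f=0$, and stop $M^{(\tau)}$ when its norm reaches $N$. The Fredholm series converges uniformly on bounded sets, so the stopped determinant has mean $1$. It is nonnegative, by Lemma 3.4 applied to $g\mathbf 1_{y'\le\tau}$ and continuity in $\tau$. Fatou's lemma as $N\to\infty$ gives $\mathbb E\mathcal Z_g\le1$. ∎

## 4 Overlap Times

Assume the hypotheses of Theorem 1.6. Constants may depend on $A$. We work in the coordinates (2.5), write $q=(z,s)$, and again denote the standard white noise in these coordinates by $\xi$. The potential becomes $\beta G\xi$, where $|G|\le A$, $G$ is supported in $\mathcal D$, and
$$\beta=t^{1/6},\qquad R=At^{-1/3},\qquad\mathcal D=\{z\ge s^2-R\}.$$
Note that $\beta^4R^2=A^2$.

Let $\ell=\sum_i\ell^{\mathcal A_i}$. For $r\le1$, define
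$$\ell_r=\beta\,\eta_r*(G\ell),\qquad\bar\ell_r=\mathbf E\ell_r,\qquad d_r=\ell_r-\bar\ell_r.$$
A prime on these objects refers to an independent ensemble. We call $\langle d_r,d_r'\rangle$ the *centered overlap time*.

### 4.1 Bounds on the Airy kernel

Put $\kappa_v(z)=\int_{\mathbb R}e^{-v|\lambda|}\mathrm{Ai}(z+\lambda)^2d\lambda$. From $\mathrm{Ai}(w)^2\le C(1+|w|)^{-1/2}$ we obtain
$$\kappa_v(z)\le C\min\big(v^{-1/2},\,v^{-1}(1+|z|)^{-1/2}\big).\tag{4.1}$$
For the second bound, split the integral at $|\lambda|=|z|/2$.

Let $v=|s-s'|>0$. The Cauchy–Schwarz inequality and the unitarity of the Airy transform give
$$|K(q,q')|\le Cv^{-1/2},\qquad\int K(q,q')^2dz'\le\kappa_v(z).\tag{4.2}$$
One of $K(q,q')$ and $K(q',q)$ is given by the first line of (2.1), and its modulus is at most $\sqrt{\rho(z)\rho(z')}$. Hence, on $\mathcal D^2$,
$$|K(q,q')K(q',q)|\le C\sqrt R\,e^{-z_+-z'_+}v^{-1/2}.\tag{4.3}$$

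### 4.2 Exponential moments of linear statistics

Fix $\sigma=R^{-20}$. For $f$ supported in $\mathcal D$, let $m(s)=\int|f(z,s)|\,dz$ and
$$Q(f)=\iint_{|s-s'|\ge\sigma}|f(q)||f(q')|K(q,q')^2dq\,dq'+(R\sigma)^{1/2}\int(m^2+m^4)\,ds.$$
This functional is monotone in $|f|$. Very short times are treated separately so that $Q$ stays bounded when $f$ concentrates on curves.

**Lemma 4.1.** *For bounded $f$ supported in $\mathcal D$,*
$$\log\mathbf E\,e^{\langle f,\ell-\rho\rangle}\le C(1+Q(f))^2.$$

*Proof.* By Fatou's lemma we may assume that $f$ has compact support. The operator $T=|f|^{1/2}K|f|^{1/2}\mathrm{sgn}f$ is then Hilbert–Schmidt, by (4.2).

The $k$-th moment of $\langle f,\ell\rangle$ is $\int\det[K(q_i,q_j)]\prod_i f(q_i)\,dq$. Centering deletes the diagonal entries of these determinants, which gives Hilbert's series for $\det_2$. By [Si, Chapter 9],
$$\mathbf Ee^{\langle f,\ell-\rho\rangle}={\det}_2(1+T)\le\exp\Big(\tfrac12|\mathrm{Tr}\,T^2|+\tfrac13|\mathrm{Tr}\,T^3|+C\|T\|_4^4\Big),$$
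where $\|\cdot\|_j$ denotes a Schatten norm.

Write $T=T_0+T_1$, where $T_0$ retains the part of the kernel with $|s-s'|<\sigma$. Then $\|T_1\|_2^2\le Q$ and $\mathrm{Tr}\,T_0T_1=0$. By (4.3),
$$|\mathrm{Tr}\,T_0^2|\le C(R\sigma)^{1/2}\int m^2.$$

Let $k(v)=|v|^{-1/2}\mathbf 1_{|v|<\sigma}$. Apply (4.2), the inequality $\prod_{i=1}^jm(s_i)\le\sum_im(s_i)^j$, and Young's inequality. This gives
$$|\mathrm{Tr}\,T_0^3|\le C\|k\|_{L^{3/2}}^3\int m^3\le C\sigma^{1/2}\int m^3,\qquad\|T_0\|_4^4\le C\|k\|_{L^{4/3}}^4\int m^4\le C\sigma\int m^4.$$
Each of the three bounds on $T_0$ is at most $CQ$.

The remaining terms of $\mathrm{Tr}\,T^3$ are bounded by multiples of $\|T_0\|_4^2\|T_1\|_2$, $\|T_0\|_4\|T_1\|_2^2$ and $\|T_1\|_2^3$. Finally, $\|T\|_4\le\|T_0\|_4+\|T_1\|_2$. ∎

### 4.3 The centered overlap

Define the random function
$$F_r=\beta^2\,\mathbf 1_{\mathcal D}\cdot\eta_r*\eta_r*\big(\mathbf 1_{\mathcal D}(\ell+\rho)\big).$$

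**Lemma 4.2.** *Uniformly in $r\le1$, we have $\mathbf EQ(F_r)\le C\log R$.*

*Proof.* The two-point function is $\rho(z)\rho(z')-K(q,q')K(q',q)$. By (2.2) and (4.3), on $\mathcal D^2$,
$$\mathbf EF_r(q)F_r(q')\le C\beta^4e^{-z_+-z_+'}\sqrt R\,\big(\sqrt R+v^{-1/2}\big).$$
Put $e(s)=\exp(-\frac12(s^2-R)_+)$, so that $e^{-z_+/2}\le e(s)$ on $\mathcal D$. By (4.1),
$$\big(\sqrt R+v^{-1/2}\big)\int_{-R}^\infty e^{-z_+/2}\kappa_v(z)\,dz\le C\big(\sqrt R+v^{-1/2}\big)\min\Big(\frac R{\sqrt v},\frac{\sqrt R}v\Big)\le\frac{CR}v.$$
Integrating first in $z'$ by (4.2), we bound the mean of the first term of $Q(F_r)$ by
$$C\beta^4R^{3/2}\iint_{|s-s'|\ge\sigma}\frac{e(s)e(s')}{|s-s'|}\,ds\,ds'\le C\beta^4R^2\log R\le C\log R.$$

For the second term, let $N_s$ count the lines in $\mathcal D$ at time $s$. Then $m(s)\le N_s+\mathbf EN_s$ and $\mathbf EN_s\le CR^{3/2}e(s)$. Since $N_s$ is a sum of independent Bernoulli variables, $\mathbf E\int(m^2+m^4)\le CR^{13/2}$. This is absorbed by the factor $(R\sigma)^{1/2}=R^{-19/2}$. ∎

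**Definition 4.3.** For $\Lambda\ge\log R$, let $\mathcal G=\mathcal G_{r,\Lambda}$ be the event that $Q(F_r)\le\Lambda$ and that distinct lines are more than $2r$ apart whenever both are in $\mathcal D$.

Only finitely many lines visit $\mathcal D$. They do so during a bounded time interval, and they are strictly ordered. Lemma 4.2 and Markov's inequality therefore give
$$\limsup_{r\to0}\mathbf P(\mathcal G^c)\le C\Lambda^{-1}\log R.\tag{4.4}$$

**Proposition 4.4.** *For $|\gamma|\le4$ and $r\le1$,*
$$\mathbf Ee^{\gamma\langle\bar\ell_r,d_r\rangle}\le e^{C\log^2R},\qquad\mathbf E\big[\mathbf 1_{\mathcal G'}e^{\gamma\langle d_r,d_r'\rangle}\big]\le e^{C\Lambda^2}.$$

*Proof.* We have $\langle\phi,d_r\rangle=\langle\beta G\,(\eta_r*\phi),\ell-\rho\rangle$.

For $\phi=\gamma\bar\ell_r$, the test function on the right is deterministic, and its modulus is at most $CF_r$ for every realization of the lines. Its $Q$-value is thus at most $C\,\mathbf EQ(F_r)$. Lemmas 4.1 and 4.2 give the first bound.

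For $\phi=\gamma d_r'$, the modulus of the test function is at most $CF_r'$. Condition on the primed ensemble and apply Lemma 4.1. ∎

## 5 Bounds on the Partition Function – Proof of Proposition 2.5 and Theorem 1.6

### 5.1 Approximation in $L^1$ – Proof of Proposition 2.5

For an event $\mathcal F\subset\mathcal G$, let $Z_r(\mathcal F)=\mathbf E[\mathbf 1_{\mathcal F}\,\mathcal E(\ell_r)]$. On $\mathcal G$, the contributions of different lines to $\ell_r$ have disjoint supports, so their Wick exponentials multiply. Lemma 3.4, with the mollification scale now measured in $z$, gives
$$Z_r(\mathcal F)\le\mathcal Z_g^r.\tag{5.1}$$

We have $\mathbb EZ_r(\mathcal F)=\mathbf P(\mathcal F)$ and
$$\mathbb EZ_r(\mathcal F)^2\le e^{\|\bar\ell_r\|^2}\,\mathbf E\big[\mathbf 1_{\mathcal G'}e^{\langle d_r,d_r'\rangle+\langle\bar\ell_r,d_r+d_r'\rangle}\big].$$
For fixed $t$ and $\Lambda$, this is bounded uniformly in $r$, by Proposition 4.4 and the Cauchy–Schwarz inequality.

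By (5.1), $(Z_r(\mathcal F)-\mathcal Z_g)_+\to0$ in probability. The second moment bound upgrades this to convergence in $L^1$. Since $\mathbb E\mathcal Z_g\le1$, any choice of events $\mathcal F_r\subset\mathcal G_{r,\Lambda}$ satisfies
$$\limsup_{r\to0}\mathbb E|\mathcal Z_g-Z_r(\mathcal F_r)|\le\limsup_{r\to0}\mathbf P(\mathcal F_r^c).\tag{5.2}$$

For Proposition 2.5, choose $A$ large enough for $g$, $g'$ and $p$. Let $\mathcal F_r$ be the part of $\mathcal G$ on which no line meets $W$. Then $Z_r(\mathcal F_r)$ is the same for $g$ and $g'$. Apply (5.2) to both, use (4.4), and let $\Lambda\to\infty$. ∎

### 5.2 Tail bounds – Proof of Theorem 1.6

Define $Y_r=\log Z_r(\mathcal G)-\xi(\bar\ell_r)+\frac12\|\bar\ell_r\|^2$. Then
$$e^{Y_r}=\mathbf E\big[\mathbf 1_{\mathcal G}\,\mathcal E(d_r)\,e^{-\langle\bar\ell_r,d_r\rangle}\big].\tag{5.3}$$
As $r\to0$, $\bar\ell_r$ converges in $L^2$ to $\beta G\rho$, which represents $g\rho_p$ in Airy coordinates.

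*Upper tail.* By (4.4) and (5.2), there are sequences $\Lambda\to\infty$ and $r\to0$ along which $e^{Y_r}\to e^{Y_g}$ in probability. Fatou's lemma, (5.3) and Proposition 4.4 give
$$\mathbb Ee^{Y_g}\le e^{C\log^2R}.\tag{5.4}$$

*Lower tail.* We combine a second moment on a good event, as in [Be], with the concentration argument of [CaH, MF], which goes back to Talagrand.

Take $\Lambda$ to be a large multiple of $\log R$, so that $\mathbf P(\mathcal G)\ge\frac12$ for small $r$. The function $Y_r$ is convex along Cameron–Martin directions. Its gradient $\nabla Y_r$ is the average of $d_r$ under the probability measure obtained by normalizing (5.3). Thus $\|\nabla Y_r\|^2$ is the average of $\langle d_r,d_r'\rangle$ under two independent copies of that measure. Jensen's inequality gives
$$\mathbb E\,e^{2Y_r+\|\nabla Y_r\|^2}\le\mathbf E\big[\mathbf 1_{\mathcal G}\mathbf 1_{\mathcal G'}e^{2\langle d_r,d_r'\rangle-\langle\bar\ell_r,d_r+d_r'\rangle}\big].$$
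By the Cauchy–Schwarz inequality we also have $\mathbb Ee^{Y_r}\ge\mathbf P(\mathcal G)^2/\mathbf Ee^{\langle\bar\ell_r,d_r\rangle}$. Proposition 4.4 therefore provides $J=C\log^2R\ge4$ such that
$$\mathbb Ee^{Y_r}\ge e^{-J},\qquad\mathbb E\,e^{2Y_r+\|\nabla Y_r\|^2}\le e^J.$$

By the Paley–Zygmund inequality, the event $\{e^{Y_r}\ge\frac12e^{-J}\}$ has probability at least $\frac14e^{-3J}$. By Markov's inequality, its intersection with $\{\|\nabla Y_r\|^2>7J\}$ has probability at most $4e^{-4J}$. Hence
$$\mathcal S=\{Y_r\ge-J-1,\ \|\nabla Y_r\|^2\le7J\}$$
has probability at least $\frac18e^{-3J}$.

For $\xi\in\mathcal S$ and $f\in L^2$, convexity gives $Y_r(\xi+f)\ge-J-1-\sqrt{7J}\,\|f\|$. By Gaussian isoperimetry, the noise lies within Cameron–Martin distance $C\sqrt J+v$ of $\mathcal S$ with probability at least $1-e^{-v^2/2}$. Therefore
$$\mathbb P\big(Y_r<-CJ-v\sqrt{7J}\big)\le e^{-v^2/2}\qquad(v\ge0).$$
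By (5.1) and the convergence $\mathcal Z_g^r\to\mathcal Z_g$, the same bound holds for $Y_g$. Together with (5.4), it gives
$$\mathbb EY_g^2\le CJ^2\le C|\log t|^4.\qquad∎$$
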